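\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\zz}{\mathbf{0}}
\newcommand{\ii}{\boldsymbol{\infty}}
\newcommand{\vb}{\bar{v}}
\newcommand{\yb}{\bar{y}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\EE}{\mathsf{E}}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator*{\Res}{Res}

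\title{Quantizing the Toda conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

The \textbf{Toda conjecture} of Eguchi and Yang \cite{EY,EHY} says that in
the Gromov-Witten theory of $\CP^1$, the descendents of the point class $Q$
generate the flows of the Toda lattice. Getzler \cite{G} deduced it from
the Virasoro constraints and a theorem of Okounkov and Pandharipande, and
proved that the descendents of the puncture operator $P$ generate further
commuting Hamiltonian flows. By work of Buryak and Rossi \cite{BR1}, the
Hamiltonians of all these flows are integrals, over spaces of stable maps,
against the double ramification cycle $\DR_g$ and the top Hodge class
$\lambda_g$. Including the other Hodge classes quantizes the hierarchy
\cite{BR2}. We prove a formula for all of the quantum Hamiltonians, in every
genus and degree, and equivariantly. The Toda conjecture is the
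$\lambda_g$-term of its non-equivariant limit.

Let $\C^\times$ act on $\CP^1$ with tangent weight $t$ at $0$. Let $\zz$ and
$\ii$ be the equivariant classes of the fixed points, so that $\zz-\ii=t$.
Let $\uu=\sum_{a\in\Z}\uu[a]e^{iax}$ be a formal loop in the equivariant
cohomology, and use the Poincar\'e pairing to define
$$
v=(\uu,\zz) , \qquad \vb=(\uu,\ii) , \qquad u=(\uu,1)=t^{-1}(v-\vb) .
$$
Write $\p=d/dx$ and $\Lambda=e^{\eps\p}$, let
$S=(\Lambda^{1/2}-\Lambda^{-1/2})/\eps\p$ be the average over an interval of
length $\eps$, and let $\oint f$ be the constant Fourier coefficient of $f$.

Let $\lambda(w)=w^g-w^{g-1}\lambda_1+\dots+(-1)^g\lambda_g$. The
\textbf{quantum Hamiltonian density} of a class $\gamma$ is
\begin{multline} \label{G}
G_\gamma(z) = (\gamma,1) + z(\gamma,\uu) + z^2 \sum_{g,n,m}
\frac{\eps^{2g}q^m}{n!} \sum_{a_0+\dots+a_n=0} e^{-ia_0x} \\ \times
\int_{[\Mbar_{g,n+1}(\CP^1,m)]^{\mathrm{virt}}} \DR_g(a_0,\dots,a_n) \,
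\lambda(w) \, \frac{\ev_0^*\gamma}{1-z\psi_0} \prod_{j=1}^n \ev_j^*\uu[a_j] ,
\end{multline}
where $\DR_g$ is pulled back from $\Mbar_{g,n+1}$, and $\DR_0=1$. The
coefficient of $z^{k+2}$ in $\oint G_\gamma(z)$ is the Hamiltonian of the
$k$th descendent of $\gamma$. These Hamiltonians commute for the product
\begin{equation} \label{star}
f\star g = f \exp \biggl( wt\eps^2 \sum_{a>0} a \Bigl(
\overleftarrow{\p}_{v[a]} \overrightarrow{\p}_{v[-a]} -
\overleftarrow{\p}_{\vb[a]} \overrightarrow{\p}_{\vb[-a]} \Bigr) \biggr) g ,
\end{equation}
whose Planck constant is given by $i\hbar=w\eps^2$. Since \eqref{G} is
homogeneous, and polynomial in $w$ in each genus, nothing is lost by taking
$t=1$ and $w$ imaginary.

Our formula involves a gas on the circle $\R/2\pi\Z$. Let $0<\eps<\pi$. A
\textbf{configuration} $X$ consists of $N$ \textbf{rods} and $M$
\textbf{antirods}; these are arcs of length $\eps$, with centres
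$y_1,\dots,y_N$ and $\yb_1,\dots,\yb_M$. The \textbf{height} $h_X(x)$ is the
number of rods containing $x$ minus the number of antirods containing $x$.
We call $X$ \textbf{admissible} if $h_X\in\{0,1\}$ almost everywhere. Put
$$
\sigma=\frac{\sin(\eps/2)}{\eps/2} , \qquad
\rho(\theta) = \biggl| 1-\frac{\sin^2(\eps/2)}{\sin^2(\theta/2)} \biggr| ,
\qquad \alpha=\frac{\zeta}{\eps\,\Gamma(1+w)} , \qquad
\bar\alpha=\frac{q\zeta^{-1}}{\eps\,\Gamma(1-w)} ,
$$
$$
V(X) = \sigma^{(N-M)w} \prod_{i<j} \rho(y_i-y_j)^w \prod_{i<j}
\rho(\yb_i-\yb_j)^{-w} \exp\Bigl( \sum_i Sv(y_i) - \sum_j S\vb(\yb_j)
\Bigr) ,
$$
and define the \textbf{partition function}
$$
Z = \sum_{N,M\ge0} \frac{\alpha^N\bar\alpha^M}{N!\,M!}
\int_{X\text{ admissible}} V(X) \, dy \, d\yb .
$$

\begin{main}
If $t=1$ and $w$ is imaginary, then
\begin{equation} \label{main}
\frac{\eps}{2\pi} \log_\star Z = \sum_{d=1}^\infty
\frac{(-d)^{d-1}\,d^{dw}}{d!\,\Gamma(1+dw)} \, \zeta^d \oint G_\zz(d) .
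\end{equation}
More precisely, the coefficient on the left of each monomial in $\zeta$, $q$
and the Fourier modes is analytic at $\eps=0$, and the corresponding
coefficient on the right is its Taylor series.
\end{main}

In Section~\ref{proof}, we prove a stronger statement, which gives the
densities $G_\zz(d)$ themselves. In Section~\ref{limits}, we extract from it
every integral in \eqref{G}, including the non-equivariant integrals for
both $P$ and $Q$. We also show there that at $w=0$, the left side of
\eqref{main} is a sum of traces formed from the Lax operator $L$ of the Toda
lattice, and that at $w=t=0$ the theorem becomes
$\oint G_Q(z)=\oint\Res e^{zL}$, which is the Toda conjecture. The passage
to $t=0$ is by a finite interpolation in each genus. When $w\ne0$, we do not
have a formula at $t=0$ which avoids this step.

The Toda conjecture has been extended before. The flows of $P$ were put in
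Lax form in \cite{CDZ,DZ}, and the equivariant theory was solved by Okounkov
and Pandharipande \cite{OP} (see also \cite{G2}). Orbifold lines are treated
in \cite{MT,MST,CM,M}, and the relative line in \cite{R}. All of these
results concern classical hierarchies. The work closest to ours is
\cite{BR2}, where a single quantum Hamiltonian of $\CP^1$ is calculated and
a recursion is given which produces the others one at a time. For the
quantum hierarchy of an elliptic curve, see \cite{RSS}. The degree $0$ part
of \eqref{G} is the quantum intermediate long wave hierarchy \cite{BR2,BH};
it is the antirods which account for maps of positive degree.

Several of our ideas are borrowed. Commuting operators are built from
multiple integrals of vertex operators in \cite{BLZ,FKSW}. Okounkov and
Pandharipande \cite{OP} evaluate descendent series at integer points and
then interpolate. The integral of Section~\ref{gas} is calculated by a
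method modelled on Aomoto's proof of Selberg's formula \cite{A}.

\numberwithin{equation}{section}

\section{The quantum double ramification hierarchy}

This section collects the geometric facts which we need. Write $v_j=\p^jv$,
and similarly for $\vb$ and $u$. Let $\cA=\C[[v,u]][v_j,u_j\mid j>0]$. The
class $\DR_g(a_0,\dots,a_n)$ is a polynomial of degree at most $2g$ in the
$a_j$ \cite{JPPZ,Sp}, so the coefficients of $G_\gamma(z)$ lie in
$\cA[[q,\eps]]$.

Let $\cW$ be the space of infinite linear combinations of those monomials in
the Fourier modes whose indices sum to zero. Each coefficient of a
$\star$-product of two such series is a finite sum, since the total index of
the contracted modes is fixed. Thus $\cW$ is an associative algebra even
when $\eps$ is a number. The constant term is a homomorphism $\cW\to\C$.

For $k\ge0$, let $g_{\gamma,k}$ be the sum over $g,n,m$ in \eqref{G},
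restricted to $2g+n>1$, with $1/(1-z\psi_0)$ replaced by the pull-back of
$\psi_0^k$ from $\Mbar_{g,n+1}$. Let $g_{\gamma,-1}=(\gamma,\uu)$. Introduce
the vector fields
$$
\ee_j = \frac{\p}{\p v_j} + \frac{\p}{\p\vb_j} , \qquad
D = \eps\frac{\p}{\p\eps} + \sum_{j\ge0} \Bigl( v_j\frac{\p}{\p v_j} +
\vb_j\frac{\p}{\p\vb_j} \Bigr) ,
$$
where $\p/\p\eps$ is taken at fixed $w$. The following theorem holds for any
cohomological field theory with unit.

\begin{theorem}[Buryak and Rossi \cite{BR2}] \label{BR}
The elements $\oint g_{\gamma,k}$ commute with each other. For $k\ge-1$,
$$
\ee_0\,g_{\gamma,k+1} = g_{\gamma,k} , \qquad
\p(D-1)g_{\gamma,k+1} = \hbar^{-1} \bigl[ g_{\gamma,k} , {\textstyle\oint}
g_{1,1} \bigr] .
$$
\end{theorem}

Write $(a)_m=a(a+1)\dots(a+m-1)$. By Givental's formula \cite{Gi}, the genus
$0$ part of $G_\zz(z)$ is
\begin{equation} \label{J}
e^{zv} \sum_{m=0}^\infty \frac{(qz^2e^u)^m}{m!\,(1+zt)_m} .
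\end{equation}
Its linear term is $z(\zz(z),\uu)$, where
$\zz(z)=\sum_m\frac{(qz^2)^m}{m!\,(1+zt)_m}(\zz+m/z)$. The comparison of
descendents with ancestors \cite{KM} says that
\begin{equation} \label{anc}
G_\zz(z) = (\zz(z),1) + \sum_{k\ge-1} z^{k+2} g_{\zz(z),k} .
\end{equation}
In particular, the coefficients of $\oint G_\zz(z)$ commute.

\begin{lemma} \label{shape}
There are polynomials $R_{g,m}$ in $z,t,w$ and $\{v_j,u_j\}_{j>0}$, of
degree at most $5g$ in $t$, such that
$$
G_\zz(z) = e^{zv} \sum_{g,m} \eps^{2g} \frac{(qe^u)^m}{(1+zt)_m} R_{g,m} .
$$
\end{lemma}
\begin{proof}
The class $\DR_g\cdot\lambda(w)$ is a pull-back under the map forgetting a
point of weight $a_j=0$, so the string and divisor equations apply at such a
point. Since $\uu=v+u\,\ii$ and $\zz\cdot\ii=0$, they give the stated
dependence on $v$ and $u$.

Now set $v=u=0$ in \eqref{anc}, keeping the derivatives. In genus $g$, only
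terms with $n\le2g$ survive, and $k+2\le3g+n$. Hence $R_{g,m}$ is a
polynomial, of degree at most $5g+2m$ in $z$. By the formula for the virtual
dimension, $G_\zz(z)$ has weight $0$ if $t,w,v_j$ have weight $1$, and
$u_j,q,z$ have weights $0,2,-1$. Thus $R_{g,m}$ has weight $-2m$, which
gives the bound in $t$.
\end{proof}

From here until the end of Section~\ref{conserved}, $t=1$ and $w$ is a
nonzero imaginary number. The \textbf{quantum Toda Hamiltonian} is
$$
H = \oint \bigl( \tfrac12v^2 + qe^{Su} \bigr) .
$$

\begin{lemma} \label{two}
Up to constants, the coefficient of $z^2$ in $\oint G_\zz(z)$ is $H$, and
$\oint g_{1,1}=\oint\bigl(\kappa-\frac{1}{24}w\eps^2(v+\vb)\bigr)$, where
$$
\kappa = \tfrac16(v^3-\vb^3) + \sum_{g>0} \eps^{2g} \bigl( c_g\,vv_{2g} +
\bar c_g\,\vb\vb_{2g} \bigr) + q \sum_{g\ge0} \eps^{2g} \kappa_g .
$$
Here $c_g$ and $\bar c_g$ are numbers, and $\kappa_g\in\cA$ depends only on
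the $u_j$, with exactly $2g$ derivatives in each term.
\end{lemma}
\begin{proof}
In both cases, the integrand has degree at most $2g+n+1$, while the virtual
dimension is $2g+n-1+2m$. Thus the terms with $m>1$ vanish. For $m=1$, only
the top degree part of the integrand contributes. This part involves only
$u$ and $\lambda_g$, and its integral is that of the classical
non-equivariant theory. The class $\lambda_g\DR_g$ is homogeneous of degree
$2g$ in the $a_j$ by Hain's formula (see \cite[\S2]{BR1}), which gives the
form of $\kappa_g$. For the first Hamiltonian, the degree $1$ term is
$q\oint e^{Su}$ by \cite{BR1} (see also \cite[Proposition~3.4]{R}).

For $m=0$, localization gives the sum of the rank one theories of the
classes $\lambda(1)$ and $\lambda(-1)$, with fields $v$ and $\vb$, the second
with a minus sign. In the first Hamiltonian, only the fixed point $0$
contributes, and the integrand is a pull-back under forgetting the $0$th
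point unless $(g,n)$ is $(0,2)$ or $(1,0)$. This leaves $\frac12\oint v^2$
and a constant. The second Hamiltonian of the rank one theory is calculated
in \cite{BR2}; for $\lambda(\pm1)$, it is a constant plus
$$
\oint \Bigl( \tfrac16v^3 \mp \tfrac{1}{24}w\eps^2v + (w\pm1) \sum_{g>0}
\frac{\eps^{2g}B_{2g}}{2\,(2g)!} \, vv_{2g} \Bigr) . \qedhere
$$
\end{proof}

The term $w\eps^2(v+\vb)/24$ is an effect of normal ordering on the circle.
We remove it by the usual change of ordering from the circle to the line. Let
$$
\ell(\theta)=\log\frac{\sin(\theta/2)}{\theta/2} , \qquad
r(\theta) = -\ell''(\theta) = \frac{1}{4\sin^2(\theta/2)} -
\frac{1}{\theta^2} = \frac{1}{12}+\cdots ,
$$
$$
\Delta = -\frac{w\eps^2}{2} \sum_{j,k\ge0} (-1)^k r^{(j+k)}(0) \Bigl(
\frac{\p^2}{\p v_j\p v_k} - \frac{\p^2}{\p\vb_j\p\vb_k} \Bigr) .
$$
The operator $\Delta$ commutes with $\p$, $D$ and $\ee_j$. It annihilates
functions of the $u_j$, so Lemma~\ref{two} says that
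$\oint g_{1,1}=\oint e^\Delta\kappa$ up to a constant. Define the
\textbf{differential degree} by $\deg v_j=\deg\vb_j=j$, $\deg\eps=-1$ and
$\deg q=0$.

\begin{proposition} \label{flat}
The series $e^{-\Delta}G_\zz(z)$ is homogeneous of differential degree $0$,
and $\ee_1G_\zz(z)=0$.
\end{proposition}
\begin{proof}
For a function $K(\theta)$, put
$$
\{f,g\}_K = \frac{-1}{w\eps^2} \Res_{y=x} \exp \Bigl( -w\eps^2 \sum_{j,k}
\p_x^j\p_y^kK(x-y) \bigl( \p_{v_j}\otimes\p_{v_k} -
\p_{\vb_j}\otimes\p_{\vb_k} \bigr) \Bigr) f(x)g(y) ,
$$
where the second factor is expanded in its Taylor series at $x$. Take
$K=\theta^{-2}+r$. Since $\sum_{a>0}ae^{\pm ia\theta}=-K(\theta)$, the
products $f(x)\star g(y)$ and $g(y)\star f(x)$ are the expansions of the
function under the residue for $\operatorname{Im}(y-x)<0$ and
$\operatorname{Im}(y-x)>0$. Integrating over $y$, we find that
$\hbar^{-1}[f,\oint g]=\{f,g\}_{\theta^{-2}+r}$. The Leibniz rule for the
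second order operator $\Delta$ gives
$$
\{e^\Delta f,e^\Delta g\}_{\theta^{-2}+r} = e^\Delta \{f,g\}_{\theta^{-2}} .
$$
Write $\{f,g\}$ for $\{f,g\}_{\theta^{-2}}$, and let
$f_k=e^{-\Delta}g_{\gamma,k}$. Theorem~\ref{BR} becomes
\begin{equation} \label{rec}
\ee_0f_{k+1}=f_k , \qquad \p(D-1)f_{k+1} = \{f_k,\kappa\} .
\end{equation}
By \eqref{anc}, it suffices to prove both assertions for the $f_k$. They
are clear for $f_{-1}$.

Giving $y-x$ degree $-1$, we see that the bracket $\{f,g\}$ raises the
differential degree by $1$. The density $\kappa$ has degree $0$, and $D$ has
eigenvalues at least $2$ on the terms of $f_{k+1}$. By induction, the second
equation in \eqref{rec} shows that each $f_k$ has degree $0$ up to an
additive constant. The first equation then shows that it has degree $0$.

Next, $\ee_1(g(y))=(\ee_1g)(y)+(y-x)(\ee_0g)(y)$, and $\ee_1\kappa=0$. Hence
$\ee_1\{f,\kappa\}-\{\ee_1f,\kappa\}$ is the residue defining $\{f,g\}$,
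with $g(y)$ replaced by $y-x$ times the value at $y$ of
$$
\ee_0\kappa = \tfrac12(v^2-\vb^2) + \sum_{g>0} \eps^{2g} ( c_gv_{2g} + \bar
c_g\vb_{2g} ) .
$$
Contracting a linear term, or contracting a quadratic term twice, gives pure
powers $(y-x)^{-n}$ with $n\ge3$, which have no residue. The single
contractions of the quadratic terms give
$\sum_j(j+1)(v_j\p_{v_j}+\vb_j\p_{\vb_j})f$, which equals $Df$ if $f$ has
degree $0$. Thus, if $\ee_1f_k=0$, then $\ee_1\{f_k,\kappa\}=Df_k$. On the
other hand, $[\ee_1,\p]=\ee_0$, so that
$$
\ee_1\p(D-1)f_{k+1} = Df_k + \p D\ee_1f_{k+1} .
$$
It follows that $D\ee_1f_{k+1}$ is a constant. It has degree $-1$ and is even
in $\eps$, so it vanishes. Since $D$ has positive eigenvalues on the terms of
$\ee_1f_{k+1}$, we conclude that $\ee_1f_{k+1}=0$.
\end{proof}

For $w=0$, the vanishing of $\ee_1G_\zz(z)$ goes back to \cite{BDGR}.

\section{The quantum Toda lattice}

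We now prove that $Z$ commutes with $H$, and that its logarithm is local.

Consider functions $f$ of a configuration which are bounded and measurable
for each $(N,M)$, and invariant under rotations and under relabelling. For
such a function, put
$$
\widehat f = \sum_{N,M} \frac{\alpha^N\bar\alpha^M}{N!\,M!} \int f(X)V(X) \,
dy \, d\yb \in \cW[[\alpha,\bar\alpha]] .
$$
The integrals converge, because $|\rho^{\pm w}|=1$. If $\chi$ is the
indicator function of the admissible configurations, then $Z=\widehat\chi$.

For $|\theta|\le\pi$, let $s(\theta)$ be the sign of $\theta$ if
$|\theta|<\eps$, and $0$ otherwise. For two configurations, put
$$
\langle X,X'\rangle = \sum_{i,j} s(y_i-y'_j) - \sum_{i,j} s(\yb_i-\yb'_j) .
$$

\begin{lemma} \label{product}
We have $\widehat f\star\widehat g=\widehat{f*g}$, where
$$
(f*g)(X) = \sum_{X=X'\sqcup X''} e^{i\pi w\langle X',X''\rangle} f(X')g(X'')
.
$$
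\end{lemma}
\begin{proof}
Multiply the $a$th term in the exponent of \eqref{star} by $\tau^a$, where
$0<\tau<1$. The resulting product of $V(X')$ and $V(X'')$ is their ordinary
product, times a factor $e^{wA(y'_i-y''_j)}$ for each pair of rods and a
factor $e^{-wA(\yb'_i-\yb''_j)}$ for each pair of antirods, where
\begin{align*}
A(\theta) &= \sum_{a>0} \frac{\tau^a}{a} \, 4\sin^2(a\eps/2) \, e^{ia\theta}
\\ &= \log(1-\tau e^{i(\theta+\eps)}) + \log(1-\tau e^{i(\theta-\eps)}) -
2\log(1-\tau e^{i\theta}) .
\end{align*}
The imaginary part of $A$ is bounded, and
$A(\theta)\to\log\rho(\theta)+i\pi s(\theta)$ almost everywhere as
$\tau\to1$. Each coefficient of the modified product of $\widehat f$ and
$\widehat g$ is a polynomial in $\tau$. Since $w$ is imaginary, the lemma
follows by dominated convergence.
\end{proof}

\begin{theorem} \label{commute}
$[H,Z]=0$.
\end{theorem}
\begin{proof}
Let $Y_x$ be the configuration consisting of one rod and one antirod, both
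centred at $x$, so that $V(Y_x)=e^{Su(x)}$. An arc centred at $y$ contains
$x\mp\eps/2$ exactly when $s(x-y)=\pm1$. Therefore
$$
\langle Y_x,X\rangle = h_X(x-\eps/2) - h_X(x+\eps/2) .
$$
If $X$ is admissible, this number is $0$ or $\pm1$, so that
$\sin(\pi w\langle Y_x,X\rangle)=\langle Y_x,X\rangle\sin\pi w$. The proof
of Lemma~\ref{product} now gives
$$
\bigl[ q{\textstyle\oint} e^{Su} , Z \bigr] = \frac{iq\sin\pi w}{\pi} \, I ,
\qquad I = \sum_{N,M} \frac{\alpha^N\bar\alpha^M}{N!\,M!} \int \chi(X)
\langle Y_x,X\rangle V(X\sqcup Y_x) \, dx \, dy \, d\yb .
$$

By \eqref{star},
$[\frac12\oint v^2,V(X)]=iw\eps^2\sum_i\p V(X)/\p y_i$. The function $V$ is
smooth along the flow which rotates all of the rods and fixes the antirods.
We integrate by parts along the orbits of this flow. On almost every orbit,
$\chi$ is a step function. It can jump only where $y_i-\yb_j\in\{0,\pm\eps\}$,
and this happens for one pair $(i,j)$ at a time.

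Near $y_i-\yb_j=\pm\eps$, the height has two consecutive steps in the same
direction, so $\chi=0$ on both sides.

Suppose that $\yb_j=x$ and $y_i=x+\delta$, with $\delta$ small. Let $X'$ be
the rest of the configuration, and let $h_\pm=h_{X'}(x\pm\eps/2)$. For
$\delta>0$, the pair lowers the height by $1$ on a short arc at $x-\eps/2$,
and raises it by $1$ on a short arc at $x+\eps/2$. Hence
$\chi(X)=\chi(X')h_-(1-h_+)$. Likewise, $\chi(X)=\chi(X')(1-h_-)h_+$ for
$\delta<0$. The jump is $\chi(X')\langle Y_x,X'\rangle$, and summing over the
$NM$ pairs, we obtain
$$
\bigl[ \tfrac12{\textstyle\oint}v^2 , Z \bigr] = -iw\eps^2\alpha\bar\alpha \,
I .
$$
Since $\eps^2\alpha\bar\alpha=q\sin(\pi w)/\pi w$, the two commutators
cancel.
\end{proof}

By Lemma~\ref{product}, $\log_\star Z=\widehat\phi$, where
\begin{equation} \label{phi}
\phi(X) = \sum_{k\ge1} \frac{(-1)^{k-1}}{k} \sum_{X=X_1\sqcup\dots\sqcup X_k}
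e^{i\pi w\sum_{a<b}\langle X_a,X_b\rangle} \chi(X_1)\dots\chi(X_k) ;
\end{equation}
the inner sum is over ordered partitions into nonempty parts. Almost every
nonempty admissible configuration has $N>M$, so the same is true on the
support of $\phi$.

The definitions of $\chi$ and $\phi$ also make sense for configurations
$\Xi=(\xi_1,\dots,\xi_N;\bar\xi_1,\dots,\bar\xi_M)$ of intervals of length
$1$ on the line. For these, put
\begin{align*}
\Omega(\Xi) &= \prod_{i<j} \bigl|1-(\xi_i-\xi_j)^{-2}\bigr|^w \prod_{i<j}
\bigl|1-(\bar\xi_i-\bar\xi_j)^{-2}\bigr|^{-w} , \\
\EE(\Xi) &= \exp\Bigl( \sum_i \Lambda^{\xi_i}Sv - \sum_j
\Lambda^{\bar\xi_j}S\vb \Bigr) .
\end{align*}
Call $\Xi$ \textbf{centred} if $\sum\xi_i=\sum\bar\xi_j$. If $N>M$, every
configuration is uniquely a translate $x+\Xi$ of a centred one, and we write
Lebesgue measure as $dx\,d\Xi$. For $d>0$, the \textbf{cluster density} is
\begin{equation} \label{F}
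F_d = \sum_{m=0}^\infty
\frac{q^m}{(d+m)!\,m!\,\Gamma(1+w)^{d+m}\,\Gamma(1-w)^m} \int
\phi(\Xi)\,\Omega(\Xi)\,\EE(\Xi)\,d\Xi ,
\end{equation}
where the integral is over centred configurations of $d+m$ rods and $m$
antirods.

Let $\cV_\mu=e^{\mu v}\C[v_1,v_2,\dots]$, define $\bar\cV_\mu$ similarly, and
let
$$
\cA_d = \prod_{m\ge0} q^m \, \cV_{d+m}\otimes\bar\cV_{-m} .
$$
By Lemma~\ref{shape}, $G_\zz(d)\in\cA_d[[\eps]]$.

\begin{proposition} \label{cluster}
The integrands in \eqref{F} are bounded and compactly supported,
$F_d\in\cA_d[[\eps]]$, and $\ee_1F_d=0$. Each coefficient of
$\frac{\eps}{2\pi}\log_\star Z$ is analytic at $\eps=0$, and
$$
\frac{\eps}{2\pi}\log_\star Z = \sum_{d>0} \zeta^d \oint e^\Delta F_d .
$$
\end{proposition}
\begin{proof}
Suppose that $X=X'\sqcup X''$, where both parts are nonempty, and no interval
of $X'$ meets an interval of $X''$. In the $*$-algebra of functions on the
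subsets of $X$, we have $\chi=\chi'*\chi''=\chi''*\chi'$, where $\chi'$ and
$\chi''$ are the restrictions of $\chi$ to the subsets of $X'$ and of $X''$.
Hence $\phi=\log\chi'+\log\chi''$, and $\phi(X)=0$. Thus $\phi$ is supported
on connected configurations, which proves the first two assertions. The third
holds because
$\ee_1\EE(\Xi)=\eps\bigl(\sum\xi_i-\sum\bar\xi_j\bigr)\EE(\Xi)$.

If $(N+M)\eps<\pi$ and $N>M$, a connected configuration on the circle is
uniquely of the form $X=x+\eps\Xi$ with $\Xi$ connected and centred. We have
$\phi(X)=\phi(\Xi)$ and $dy\,d\yb=\eps^{N+M-1}dx\,d\Xi$. Put
$b(\xi)=\ell(\eps\xi+\eps)+\ell(\eps\xi-\eps)-2\ell(\eps\xi)$. Then
$\sigma=e^{b(0)/2}$ and $\rho(\eps\xi)=|1-\xi^{-2}|e^{b(\xi)}$, so that
$$
V(x+\eps\Xi) = \Omega(\Xi)\,e^{B}\,\EE(\Xi) , \qquad B = \frac{w}{2} \Bigl(
\sum_{i,j} b(\xi_i-\xi_j) - \sum_{i,j} b(\bar\xi_i-\bar\xi_j) \Bigr) .
$$
The coefficients of $e^B\EE(\Xi)$ are analytic at $\eps=0$, uniformly for
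$\Xi$ in a compact set. Finally, $b(\xi)$ is the integral of $-r(y-y')$ over
two intervals of length $\eps$ whose centres differ by $\eps\xi$. Since
$\eps S$ is integration over such an interval, $\Delta\EE(\Xi)=B\,\EE(\Xi)$.
\end{proof}

\section{Conserved densities} \label{conserved}

The next result shows that $H$ alone determines $G_\zz(d)$ up to a scalar.
It is a variant of a familiar rigidity property of the Hopf equation (compare
\cite{B}).

\begin{proposition} \label{unique}
Let $d>0$ and $f\in\cA_d[[\eps]]$. If $[\oint f,H]=0$ and $\ee_1f=0$, then
$f=c(\eps)G_\zz(d)$ for some $c(\eps)\in\C[[\eps]]$.
\end{proposition}
\begin{proof}
By \eqref{anc}, Lemma~\ref{two} and Proposition~\ref{flat}, $G_\zz(z)$
satisfies both hypotheses. Its coefficients are rational in $z$ and regular
at $z=d$, so $G_\zz(d)$ does too. At the origin, where $q$ and all of the
$v_j,\vb_j$ vanish, $G_\zz(d)=1+O(\eps)$. Subtracting a multiple of it, we
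may assume that $f$ vanishes at the origin, and we must show that $f=0$.

If not, replace $f$ by its leading coefficient in $\eps$. Then
$f=\sum_mq^mf_m\in\cA_d$ is conserved by the dispersionless classical flow of
$H$. This flow is $\p'+q\delta$, where $\p'$ and $\delta$ are the derivations
commuting with $\p$ such that
$$
\p'v=v_1 , \qquad \p'\vb=0 , \qquad \delta v=\delta\vb=\p e^{v-\vb} .
$$
Thus
\begin{equation} \label{cons}
\oint \p'f_0=0 , \qquad \oint(\p'f_m+\delta f_{m-1})=0 \quad (m>0) .
\end{equation}

The kernel of $\oint$ on $\cV_{d+m}\otimes\bar\cV_{-m}$ is the image of $\p$.
Indeed, if $\oint g=0$, then the variational derivative of $g$ with respect
to $v$ vanishes, and it is congruent to $(d+m)g$ modulo the image of $\p$.

For $\mu\ne0$, the spaces $\cV_\mu$ and $\bar\cV_\mu$ are non-negatively
graded $\C[\p]$-modules on which $\p$ is injective, so they are free.
Likewise, $\bar\cV_0$ is the sum of $\C$ and a free module. The quotient of a
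tensor product of free modules by the image of $\p$ is free over $\C[\p']$.
Hence $\p'$ is injective on $\oint\cV_{d+m}\otimes\bar\cV_{-m}$ for $m>0$,
while for $m=0$ its kernel is $\oint\cV_d$. In particular,
$\oint f_0=\oint g$ for some $g\in\cV_d$.

Set $\vb=0$ in the case $m=1$ of \eqref{cons}. Since $\p'$ becomes $\p$, we
find that $\oint g$ is conserved by the flow $\delta p=pp_1$, where $p=e^v$
and $p_j=\p^jp$. Its variational derivative
$E\in\C[p^{\pm1}][p_1,p_2,\dots]$ with respect to $p$ therefore satisfies the
adjoint linearized equation $(\delta-p\p)E=0$. Now $(\delta-p\p)p=0$ and
$(\delta-p\p)p_1=p_1^2$, while for $j>1$,
$$
(\delta-p\p)p_j = (j+1)p_1p_j + \text{a polynomial in $p_2,\dots,p_{j-1}$} .
$$
Order the monomials in $p_1,p_2,\dots$ lexicographically, starting with the
highest derivative. If the leading monomial $\mathsf{m}$ of $E$ were not $1$,
then $p_1\mathsf{m}$ would occur in $(\delta-p\p)E$. Hence $E$ depends only
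on $p$, and $\oint g$ is a multiple of $\oint e^{dv}$. Since $f$ vanishes at
the origin, $\oint f_0=0$. By \eqref{cons} and induction, $\oint f_m=0$ for
all $m$.

Thus $f_m=\p g$ for some $g\in\cV_{d+m}\otimes\bar\cV_{-m}$. On this space,
$[\ee_1,\p]=\ee_0=d$. If $g\ne0$, let $n$ be maximal with $\ee_1^ng\ne0$.
Then $\ee_1^{n+1}f_m=(n+1)d\,\ee_1^ng\ne0$, contrary to hypothesis. Hence
$f=0$.
\end{proof}

\section{A gas of hard rods} \label{gas}

To find the scalar, we calculate the cluster integrals of the gas of rods in
the absence of fields. In this section, $\operatorname{Re}w\ge0$.

Let $k_w(\xi)=(1-\xi^{-2})^w$ for $|\xi|>1$, and $k_w(\xi)=0$ otherwise. Let
$B$ be a finite set and let $I\subset B$. For $i,j\in B$, let
$k_{ij}=k_{w-1}(\xi_i-\xi_j)$ if both lie in $I$, and
$k_{ij}=k_w(\xi_i-\xi_j)$ otherwise. (We take $I$ to be empty unless $w>2$.)
Put
$$
E_{B,I} = \prod_{\{i,j\}\subset B} k_{ij} , \qquad
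U_{B,I} = \sum_{\mathsf{G}} \prod_{\{i,j\}\in\mathsf{G}} (k_{ij}-1) ,
$$
where $\mathsf{G}$ runs over the connected graphs with vertex set $B$.
Expanding the product gives \textbf{Mayer's formula}: $E_{B,I}$ is the sum,
over all partitions of $B$, of the product of $U_{C,I\cap C}$ over the parts
$C$. For $|B|=d$, define
$$
C_d(w) = \int_{\R^d/\R} U_{B,\emptyset} \, d\xi .
$$

Write $\xi_I=\sum_{i\in I}\xi_i$ and $\p_I=\sum_{i\in I}\p/\p\xi_i$. Let
$E_B^m$ and $U_B^m$ be the sums of $E_{B,I}$ and $U_{B,I}$ over the subsets
with $|I|=m$.

\begin{lemma} \label{aomoto}
If $w>2$, then $\sum_{|I|=m}\p_IU_{B,I}=0$, and
$$
\sum_{|I|=m} \xi_I\,\p_IU_{B,I} = w \bigl( (m+1)U_B^{m+1} - (|B|-m)U_B^m
\bigr) .
$$
\end{lemma}
\begin{proof}
We first prove these formulas with $E$ in place of $U$. All of the functions
are continuously differentiable, and we may assume that $|\xi_i-\xi_j|>1$ for
all $i\ne j$. For $|J|=m+1$ and $j\in J$, let
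$T_{J,j}=\prod_{i\in J\setminus j}(1-(\xi_j-\xi_i)^{-2})$. Apply the residue
theorem to the function $(x-c)\prod_{i\in J}(1-(x-\xi_i)^{-2})$. We find that
for any $c$,
$$
\sum_{j\in J} \Bigl( (\xi_j-c)\frac{\p T_{J,j}}{\p\xi_j} + T_{J,j} \Bigr) =
m+1 .
$$
We have $E_{B,J\setminus j}=E_{B,J}T_{J,j}$ and
$\p_IE_{B,I}=-w\sum_{j\notin I}E_{B,I\cup j}\,\p T_{I\cup j,j}/\p\xi_j$.
Taking $c=\xi_J$, we obtain
$$
\sum_{|I|=m}\xi_I\,\p_IE_{B,I} = w \sum_J E_{B,J} \sum_{j\in J}
(\xi_j-\xi_J)\frac{\p T_{J,j}}{\p\xi_j} = w \sum_J E_{B,J} \Bigl(
m+1-\sum_{j\in J}T_{J,j} \Bigr) ,
$$
which is the second formula. The first follows from it on translating all of
the $\xi_i$.

To pass to $U$, take commuting variables $\theta_i$ with $\theta_i^2=0$, and
put
$$
\mathbf{E} = \sum_{I\subset C\subset B} s^{|I|} e^{p\xi_I}
E_{C,I}(\xi+\tau1_I) \prod_{i\in C}\theta_i ,
$$
where $1_I$ is the indicator vector of $I$. Define $\mathbf{U}$ in the same
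way, summing over nonempty $C$. Mayer's formula says that
$\mathbf{E}=\exp\mathbf{U}$. We have shown that at $p=\tau=0$,
$$
\p_\tau\mathbf{E}=0 , \qquad \p_p\p_\tau\mathbf{E} = w \Bigl( (1+s)\p_s -
\sum_i\theta_i\p_{\theta_i} \Bigr) \mathbf{E} .
$$
The operator on the right is a derivation, so $\mathbf{U}$ satisfies the same
two equations.
\end{proof}

\begin{proposition} \label{selberg}
For $\operatorname{Re}w\ge0$,
$$
C_d(w) = (-d)^{d-1} \, \frac{d^{dw}\,\Gamma(1+w)^d}{\Gamma(1+dw)} .
$$
\end{proposition}
\begin{proof}
We have $|k_w-1|\le2$, and $|k_w(\xi)-1|\le2|w|\xi^{-2}$ for $|\xi|\ge2$.
Thus $\int|k_w-1|=O(1+|w|^{1/2})$. Choosing a spanning tree in each graph, we
see that $U_{B,I}$ is integrable, that $C_d$ is holomorphic for
$\operatorname{Re}w>0$ and continuous up to the boundary, and that
$C_d(w)=O(1+|w|^{(d-1)/2})$.

Let $w>2$, and let $A_m=\int U_B^m$, so that $A_0=C_d(w)$ and $A_d=C_d(w-1)$.
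By the first formula of Lemma~\ref{aomoto}, we may replace $\xi_I\p_I$ in the
second by $(\xi_I-\frac{m}{d}\xi_B)\p_I$. This is a linear vector field on
$\R^d/\R$, with divergence $m(d-m)/d$. Multiply by a cutoff $\eta(\xi/R)$ and
integrate by parts. The derivative of the cutoff along a linear vector field
is bounded uniformly in $R$, and tends to zero pointwise. In the limit, we
obtain
$$
-\frac{m(d-m)}{d}A_m = w\bigl( (m+1)A_{m+1}-(d-m)A_m \bigr) ,
$$
that is, $A_{m+1}=\frac{d-m}{m+1}\cdot\frac{dw-m}{dw}A_m$. Therefore
$$
C_d(w-1) = C_d(w) \prod_{m=0}^{d-1} \frac{dw-m}{dw} .
$$

The function $d^{dw}\Gamma(1+w)^d/\Gamma(1+dw)$ satisfies the same equation.
It has no zeros in the half-plane, and by Stirling's formula its modulus is
comparable to $|w|^{(d-1)/2}$ for large $w$. The quotient of $C_d(w)$ by it is
thus periodic, holomorphic and bounded, hence constant.

Finally, $C_d(0)=(-d)^{d-1}$ is the classical value for hard rods \cite{T}.
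Indeed, the configurations of $d$ disjoint unit rods on a circle of large
length $R$ have volume $R(R-d)^{d-1}$, and by Mayer's formula, the
coefficient of $R$ in this polynomial is $C_d(0)$.
\end{proof}

\section{The quantum Toda theorem} \label{proof}

We now prove the theorem at the level of densities. Formula \eqref{main}
follows from it by Proposition~\ref{cluster}.

\begin{theorem} \label{density}
If $t=1$, $w$ is imaginary and $d>0$, then
$$
e^\Delta F_d = \frac{(-d)^{d-1}\,d^{dw}}{d!\,\Gamma(1+dw)} \, G_\zz(d) .
$$
\end{theorem}
\begin{proof}
Both sides are continuous in $w$, so we may assume that $w\ne0$. By
Theorem~\ref{commute}, $[H,\log_\star Z]=0$ for real $\eps$. Each coefficient
of this equation is a finite sum, so we may expand it at $\eps=0$.
Proposition~\ref{cluster} then shows that $e^\Delta F_d$ satisfies the
hypotheses of Proposition~\ref{unique}. Hence
$$
F_d = c(\eps) \, e^{-\Delta}G_\zz(d) .
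$$
Evaluate this at the origin. There, the left side is independent of $\eps$ by
\eqref{F}, while $e^{-\Delta}G_\zz(d)=1$ by Proposition~\ref{flat} and
\eqref{J}. Thus $c(\eps)$ is a constant $c$.

It follows that $c$ is the limit, as $\eps\to0$, of the coefficient of
$\zeta^dq^0$ in the constant term of $\frac{\eps}{2\pi}\log_\star Z$. Taking
the constant term is a homomorphism, so we may instead take the ordinary
logarithm of the constant term of $Z$. By Mayer's formula, the coefficient in
question is
$$
\frac{\sigma^{dw}}{d!\,\Gamma(1+w)^d} \, C_d^\eps(w) ,
$$
where $C_d^\eps(w)$ is defined like $C_d(w)$, but on a circle of length
$2\pi/\eps$, and with $\rho(\eps\xi)^w$ in place of $(1-\xi^{-2})^w$. For
$1<|\xi|\le\pi/\eps$, we have $0<1-\rho(\eps\xi)\le\pi^2/4\xi^2$. In each
graph, use the differences along a spanning tree as coordinates; dominated
convergence then gives $C_d^\eps(w)\to C_d(w)$. Proposition~\ref{selberg}
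completes the proof.
\end{proof}

For example, when $d=1$ we have $\phi=\chi$, and the theorem says that
\begin{multline*}
e^{-\Delta}G_\zz(1) = e^{Sv} + q \, \frac{\sin\pi w}{\pi w}
\int_{\substack{a,b>0\\a+b<1}} \bigl( (a+b)^{-2}-1 \bigr)^w \\ \times
\exp\bigl( \Lambda^{-a}Sv + \Lambda^bSv - \Lambda^{b-a}S\vb \bigr) \, da \,
db + O(q^2) .
\end{multline*}
The coefficient of $q$ in genus $0$ is $\frac12e^{v+u}$, as in \eqref{J}. In
genus $1$, it contains the term $\frac{1}{48}(3-2w)(v_2+u_2)$, which may be
checked directly from \eqref{G} using
$\DR_1(-a,a)=a^2\psi_0-\lambda_1$.

\section{The non-equivariant and classical limits} \label{limits}

We now restore $t$. By the homogeneity noted in the proof of
Lemma~\ref{shape}, the value of $G_\zz(z)$ at $zt=d$ is obtained from
Theorem~\ref{density} by the substitution
$$
(v,\vb,w,q) \mapsto (v/t,\vb/t,w/t,q/t^2) .
$$
Each coefficient is polynomial in $w$, so the restriction to imaginary $w/t$
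is harmless. In this way, the theorem gives $R_{g,m}|_{t=d/z}$ for every
$d>0$.

\begin{corollary}
All of the integrals in \eqref{G} are determined by the cluster integrals
\eqref{F}, through the formulas
\begin{gather*}
R_{g,m} = \sum_{d=1}^{5g+1} R_{g,m}|_{t=d/z} \prod_{\substack{1\le k\le5g+1\\
k\ne d}} \frac{zt-k}{d-k} , \\
G_{\ii}(z) = G_\zz(z)|_{(t,v,u)\mapsto(-t,v-tu,u)} , \qquad
G_1(z) = t^{-1} \bigl( G_\zz(z)-G_{\ii}(z) \bigr) .
\end{gather*}
The non-equivariant quantum Hamiltonian densities are $G_Q=G_\zz|_{t=0}$ and
$G_P=G_1|_{t=0}$.
\end{corollary}
\begin{proof}
The first formula is Lagrange interpolation, by Lemma~\ref{shape}. The second
follows on exchanging the fixed points, and the third from $\zz-\ii=t$.
\end{proof}

It remains to identify the classical limit. The \textbf{Lax operator} is
$$
L = \zeta\Lambda + v + \zeta^{-1}\Lambda^{-1/2}\,qe^{Su}\,\Lambda^{-1/2} .
$$
Write $[\zeta^d]$ for the coefficient of $\zeta^d$, and $\Res=[\zeta^0]$.

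\begin{corollary} \label{classical}
If $w=0$ and $zt=d$ is a non-negative integer, then
$$
\oint G_\zz(z) = \frac{d!}{z^d} \oint [\zeta^d] \, e^{z(L-t\eps\p)} .
$$
In particular, $\oint G_Q(z)=\oint\Res e^{zL}$.
\end{corollary}
\begin{proof}
First let $t=1$ and $d>0$. In a configuration of $n$ intervals on the line,
let $a_i$ be the end of the $i$th interval at which the height increases, and
let $b_i$ be the other end. We claim that almost everywhere,
$$
\chi = \det\bigl( 1_{a_j<b_i} \bigr) .
$$
If the $a_j$ and the $b_i$ are each sorted, the matrix is triangular with unit
diagonal when they interlace, starting with an $a_j$, and it is singular
otherwise. This interlacing is admissibility. The sign introduced by sorting
is the parity of the number of overlapping pairs of a rod and an antirod. In
an admissible configuration, the height is $1$ just outside both ends of an
antirod. Thus each antirod overlaps two more rods than it overlaps other
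antirods. Summing over the antirods, we see that the number of such pairs is
even, which proves the claim.

At $w=0$, \eqref{phi} is the connected part of this determinant. That is,
$\phi$ equals $(-1)^{n-1}=(-1)^{d-1}$ times the number of cyclic orders in
which all of the gaps $s_i=b_i-a_{i+1}$ are positive. These gaps sum to $d$.
Hence
$$
\oint F_d = (-1)^{d-1} \sum \frac{q^m}{n} \oint \int_{s_1+\dots+s_n=d} \EE \,
ds ,
$$
where the sum is over words of length $n=d+2m$ in $d+m$ rods and $m$
antirods.

On the other hand, if $\eps\p\varphi=v$, then
$$
e^{-\varphi}(L-\eps\p)e^\varphi = -\eps\p +
\zeta\Lambda^{1/2}e^{Sv}\Lambda^{1/2} +
q\zeta^{-1}\Lambda^{-1/2}e^{-S\vb}\Lambda^{-1/2} .
$$
Expand the exponential of $d$ times this operator around $-d\eps\p$, by
Duhamel's formula. The coefficient of $\zeta^d$ is a multiplication operator,
so it is unaffected by the conjugation. It is the sum over the same words of
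$q^m\int_{s_0+\dots+s_n=d}\EE\,ds$, where the first interval has $a_1=-s_0$.
After we apply $\oint$, the variables $s_0$ and $s_n$ enter only through
their sum, which is the last cyclic gap. The integral over the cyclic gaps is
therefore weighted by that gap, whose average under cyclic rotation is $d/n$.
Thus
$$
\oint F_d = \frac{(-1)^{d-1}}{d} \oint [\zeta^d] \, e^{d(L-\eps\p)} .
$$
Since $\Delta=0$, Theorem~\ref{density} and homogeneity give the corollary for
$d>0$.

To include $d=0$, fix $z$ and put $t=d/z$. Consider the coefficient of a
monomial in the modes of $v$ and $u$, $\eps$ and $q$, of degree $m$ in $q$,
and multiply it by $(d+1)_m$. On the left, we obtain a polynomial in $d$, by
Lemma~\ref{shape}. On the right, expand around $z\zeta\Lambda-d\eps\p$, and
apply the operator to the function $1$. For all $d\ge0$, we obtain a
coefficient of a finite linear combination, independent of $d$, of the
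integrals
$$
\int_{s_0+\dots+s_n=1} \Bigl( \sum_j s_je^{iK_j\eps} \Bigr)^{d+m}
e^{-id\eps\sum_js_jK_j} \, ds , \qquad K_j\in\Z .
$$
This is also a polynomial in $d$. The two polynomials agree for $d>0$, hence
at $d=0$.
\end{proof}

Let $F$ be the Gromov-Witten potential of $\CP^1$, and let $\nabla=S\p$. The
dictionary of \cite[Theorem~1.1]{BR1} identifies the classical
non-equivariant hierarchy with that of $F$, by $v=\nabla\p_QF$ and
$Su=\nabla^2F$. (Its proof in \cite{BR1} uses the Toda conjecture; for the
equivalence of the two hierarchies in general, see \cite{BLS}.) These are the
variables of \cite{G}, and their Poisson bracket is the first bracket of the
Toda lattice. By Corollary~\ref{classical}, the Hamiltonian of the
$(k-1)$st descendent of $Q$ is $h_k/k!$, where
$h_k=\frac{1}{k+1}\oint\Res L^{k+1}$. This is the Toda conjecture, in the form
$k!\,\p_{k-1,Q}=\delta_k$ of \cite{G}.

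\end{document}
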